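\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\HH}{\op{H}}
\newcommand{\RG}{\op{R}\Gamma}
\newcommand{\BC}{\op{BC}}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Div}{\op{Div}}
\newcommand{\Gr}{\op{Gr}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\et}{\mathrm{\acute{e}t}}

\begin{document}

\title[The isomorphism conjecture for continuous cohomology]{The Friedlander--Milnor conjecture for continuous cohomology of $p$-adic groups}
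\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the continuous $p$-adic form of the isomorphism conjecture of Friedlander and Milnor at the residue characteristic. For every prime $p$ and every linear algebraic group $G$ over $\Qbar$, the inverse limit of the continuous mod $p$ cohomology of the groups $G(E)$, for $E/\Q_p$ finite, is the cohomology of the classifying space of $G$. The proof views $G(E)$ as the automorphism group of the trivial bundle on the Fargues--Fontaine curve. The conjecture for discrete groups remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a linear algebraic group over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. The isomorphism conjecture of Friedlander and Milnor \cite{FM84,Mil83} predicts that the comparison map
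$$
\HH^\bullet_{\et}(BG,\F_\ell)\to\HH^\bullet(G(k),\F_\ell)
$$
is bijective. It is known for solvable groups, for $k=\overline{\F}_q$ \cite{FM84}, for the stable general linear group \cite{Sus83}, and for $\op{GL}_n(\mathbb{C})$ in degrees below $\frac53n-1$ \cite{GKRW}. For $\op{SL}_2$, Wendt \cite{Wen14} studied the problem through vector bundles on curves. He showed that decomposable bundles account for the predicted homology, so that the conjecture becomes the vanishing, in the limit over all curves, of a remaining cuspidal part.

When $k$ has a topology, one can ask whether cochains which respect the topology give the predicted answer. For $k=\mathbb{C}$ and Borel cochains they do, by a theorem of Wigner \cite{Wig73}. For $k=\Qbar$ and $\ell\neq p$, pro-$p$ subgroups are invisible and one is led back to finite groups of Lie type. The case $\ell=p$ is of a different nature. The group $G(E)$ is a $p$-adic Lie group of dimension $[E:\Q_p]\dim G$, and its continuous cohomology is large. Degree two is classical \cite{Moo68}, and the stable linear group is accessible through $K$-theory \cite{Sus83,Pan86}. The computations in all degrees that we know of rest on Lazard's theory and require small ramification and large $p$, cf. \cite{KS24,DLH25}. They do not reach the limit over $E$, even for $\op{SL}_2$.

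The main result settles this case, with no restriction on the group, the prime or the degree.

\begin{mainthm}
\label{thm:main}
Let $p$ be a prime and let $G$ be a linear algebraic group over $\Qbar$. Let $E\subset\Qbar$ run through the finite extensions of a field of definition of $G$ which is finite over $\Q_p$. Then the comparison map induces an isomorphism of graded rings
$$
\HH^\bullet_{\et}(BG,\F_p)\stackrel{\cong}{\longrightarrow}\varprojlim_E\HH^\bullet_{\cts}(G(E),\F_p).
$$
More precisely, fix a degree $i$. For $E$ large, $\HH^i_{\et}(BG,\F_p)$ injects into $\HH^i_{\cts}(G(E),\F_p)$. For every $E$ there is $E'\supset E$ such that each class in $\HH^i_{\cts}(G(E'),\F_p)$ restricts on $G(E)$ to a class coming from $BG$.
\end{mainthm}

The left side is the singular cohomology of the classifying space of the corresponding complex Lie group. The right side is the cohomology of $G(\Qbar)$ computed with cochains which are locally constant on every $G(E)$. For $\op{SL}_n$ both are $\F_p[c_2,\dots,c_n]$. Torsion primes, such as $2,3,5$ for $E_8$, are included.

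Since $\Qbar$ is abstractly isomorphic to $\mathbb{C}$, the theorem bears on the original conjecture: the $p$-adic topology supplies no counterexample. Put
$$
\HH_\bullet^{\cts}(G(\Qbar),\F_p)=\colim_E\op{Hom}\left(\HH^\bullet_{\cts}(G(E),\F_p),\F_p\right).
$$

\begin{corollary}
\label{cor:main}
Let $k=\Qbar$, let $G$ be a reductive group over $k$, and let $\kappa:\HH_\bullet(G(k),\F_p)\to\HH^{\cts}_\bullet(G(k),\F_p)$ be the natural map.
\begin{enumerate}
\item Rigidity holds in continuous homology. If $V$ is a connected affine variety over $k$, the specialization $\HH_\bullet(G(k[V]),\F_p)\to\HH_\bullet^{\cts}(G(k),\F_p)$ at a point of $V(k)$ does not depend on the point.
\item The isomorphism conjecture for $G$ over $\mathbb{C}$ at the prime $p$ holds if and only if $\kappa$ is injective.
\item For $G=\op{SL}_2$ and $p$ odd, the normalizer $N$ of a maximal torus gives an isomorphism $\HH_\bullet(N(k),\F_p)\cong\HH^{\cts}_\bullet(\op{SL}_2(k),\F_p)$. Thus the continuous homology has no cuspidal part.
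\end{enumerate}
\end{corollary}

We do not prove that $\kappa$ is injective, so the conjecture for discrete groups is not settled here.

Milnor stated his conjecture as the acyclicity of the homotopy fibre of $BG^\delta\to BG$. What we prove is the corresponding statement for the quotient of the analytic group $G^{\an}$ over $\mathbb{C}_p$ by $G(E)$. The terminology is explained in Definition~\ref{def:acyclic}.

\begin{mainthm}
\label{thm:fibre}
Let $G$ be a linear algebraic group over $\Qbar$. Then the direct system of v-sheaves $\mathcal{Q}_E(G)=G^{\an}/G(E)$ is pro-acyclic for $\F_p$-cohomology.
\end{mainthm}

As in \cite{Wen14}, the group is studied through bundles on a curve, but the curve is now that of Fargues and Fontaine. The space $\mathcal{Q}_E(G)$ is the locus of trivial bundles in the stack $\mathcal{B}_E$ of framed $G$-bundles. For mod $p$ cohomology its complement turns out to have codimension greater than $[E:\Q_p]$, so in the limit we may replace $\mathcal{Q}_E(G)$ by $\mathcal{B}_E$. This stack is then analysed by means of meromorphic trivializations. The first step has no counterpart for $\ell\neq p$ or for discrete groups.

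The second step follows the pattern of Gaitsgory's contractibility theorem for rational maps \cite{Gai13} and of non-abelian Poincar\'e duality \cite{GL19}. In rank one it is close to Fargues' geometric class field theory \cite{Far20}. We rely on the geometry of Fargues and Scholze \cite{FS}, and on the duality theory of Mann \cite{Man22} and Hansen and Mann \cite{HM22}. Computations of $p$-adic cohomology of a related kind, with other aims, can be found in \cite{ALM24,BMR26}.

\subsection{Structure of the paper:}
Section~\ref{sec:prelims} collects the results we quote. Section~\ref{sec:bc} shows that Banach--Colmez spaces of large slope are acyclic, and Section~\ref{sec:strata} estimates the codimension of the non-trivial bundles. In Section~\ref{sec:mero} we replace $\mathcal{B}_E$ by a Grassmannian, whose cohomology is studied in Section~\ref{sec:gr}. The main results are deduced in Section~\ref{sec:proofs}. Appendix~\ref{sec:poly} contains a lemma on polynomial functors.

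\section{Preliminaries: v-stacks, duality, bundles on the curve}
\label{sec:prelims}

This section fixes the notation and states the foundational results used later. We follow \cite{Sch17,FS}.
\begin{itemize}
\item $C=\mathbb{C}_p^\flat$, and all v-stacks are small and lie over $\ast=\op{Spd}C$.
\item $E\subset\Qbar$ is a finite extension of $\Q_p$ of degree $m$ which contains a fixed primitive $p$-th root of unity $\zeta$. Direct and inverse systems are indexed by these fields.
\item A \emph{test space} is a strictly totally disconnected perfectoid space over $\ast$, subject to the usual cardinality bound.
\item $\RG(Y)$ and $\HH^\bullet(Y)$ denote v-cohomology with coefficients in $\F_p$.
\end{itemize}

For a $p$-adic Lie group $\Gamma$ we have $\HH^\bullet(B\Gamma)=\HH^\bullet_{\cts}(\Gamma,\F_p)$. If $T$ is a qcqs v-sheaf over a test space $S$, then $\HH^b(T)$ is the group of sections of a sheaf on the profinite set $\pi_0S$. The stalk of this sheaf at a component is the cohomology of the part of $T$ over that component, cf. \cite[\S14]{Sch17}.

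\subsection{Acyclic maps}

\begin{definition}
\label{def:acyclic}
A map $f$ of v-stacks is \emph{acyclic} if $\F_p\to\op{R}f_\ast\F_p$ is an isomorphism on the v-site. A v-stack is acyclic if its map to $\ast$ is. A direct system $(Y_E)$ is \emph{pro-acyclic} if for all $i$ and $E$ there is $E'$ with the following property: for all test spaces $B$, the transition map from level $E'$ to level $E$ vanishes on $\HH^i$ of the cone of $\RG(B)\to\RG(B\times Y_\bullet)$.
\end{definition}

Acyclicity is v-local on the target, and is preserved by base change, composition and filtered colimits of the source. For example $BE$ is acyclic: $E$ is the union of the groups $p^{-j}\Oo_E$, and the restriction maps between them vanish in positive degrees.

\begin{lemma}
\label{lem:leray}
Let $f_E:Y_E\to Y'_E$ be a map of direct systems and let $(F_E)$ be pro-acyclic. Assume that for each $E$, v-locally on $Y_E'$, the system $(Y'_E\times_{Y'_{E'}}Y_{E'})_{E'\supset E}$ is the product with $(F_{E'})$. Then $\HH^i(B\times Y'_E)\to\HH^i(B\times Y_E)$ is an isomorphism of pro-groups for each $i$, uniformly in $B$.
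\end{lemma}

\begin{proof}
The cone of $\F_p\to\op{R}f_{E\ast}\F_p$ lies in degrees $\geq-1$. For $E'$ large, the transition map between these cones vanishes on cohomology sheaves in degrees $\leq i$. A composite of $i+2$ such maps vanishes on hypercohomology in degrees $\leq i$.
\end{proof}

\subsection{Recollection on duality}
\label{sec:duality}

Mann \cite{Man22} attaches to a v-stack $Y$ the category $\mathcal{D}(Y)=\mathcal{D}^a_\square(\Oo^+_Y/\pi)^\varphi$, with unit $1$, and constructs six functors on these categories. The extension to non-representable maps is in \cite{HM22} and \cite[Theorem 3.4.11]{HeM24}. By \emph{smooth} we always mean $p$-cohomologically smooth. We use the following facts.
\begin{enumerate}[(D1)]
\item The functors $f_!$ satisfy base change, and $f_!=f_\ast$ for proper $f$ of finite $p$-cohomological dimension.
\item Perfect complexes of \'etale $\F_p$-sheaves embed fully faithfully into $\mathcal{D}(Y)$, with image the dualizable objects. For smooth $f$ it follows that $f^!1$ is locally of the form $L[\delta]$, with $L$ a local system of rank one. We call $\delta$ the \emph{dimension} of $f$.
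\item Smoothness is stable under composition and base change, and dimensions add. It is v-local on the target, and can be checked after composing with a smooth surjection onto the source.
\item A smooth map of analytic adic spaces over $\Q_p$ of relative dimension $d$ is smooth, with $f^!1=1(d)[2d]$.
\item For a $p$-adic Lie group $\Gamma$, the stack $B\Gamma$ is smooth of dimension $\dim_{\Q_p}\Gamma$ \cite{HM22}.
\end{enumerate}

All closed substacks below are stable under generalization. For such a substack $i:Z\to Y$ with open complement $j$ there is a triangle $j_!1\to1\to i_\ast1$. This can be checked over a test space, where $Z$ is an intersection of open and closed subsets.

\begin{lemma}
\label{lem:purity}
Let $Z\subset Y$ be closed, with $Y$ and $Z$ smooth of dimensions $\delta$ and $\delta'$ over a common base. Then $\HH^i_Z(Y)=0$ for $i<\delta-\delta'$.
\end{lemma}

\begin{proof}
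The functor $i^!$ takes the invertible dualizing complex of $Y$ to that of $Z$. Hence $i^!1=L[\delta'-\delta]$ for a local system $L$. The triangle and (D2) give $\RG_Z(Y)=\RG(Z,L)[\delta'-\delta]$.
\end{proof}

An \emph{affine line bundle} is a map which is a v-torsor under a line bundle on an untilt of its target over $\Q_p(\zeta)$.

\begin{lemma}
\label{lem:line}
An affine line bundle $f$ is smooth of dimension $2$ and acyclic, and there is a canonical isomorphism $f_!1\cong1[-2]$.
\end{lemma}

\begin{proof}
Smoothness is (D3) and (D4). Complete $f$ to a $\mathbb{P}^1$-bundle $\bar f$. As $\bar f$ is proper and smooth, $\bar f_\ast1$ is dualizable, so by (D2) it can be computed on geometric fibres. Using $\zeta$ to trivialize $\mu_p$, the first Chern class of the section at infinity gives $\bar f_\ast1=1\oplus1[-2]$. Removing that section gives $f_!1=1[-2]$. Finally $f_\ast1$ is the dual of $f_!1[2]$, which is $1$.
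\end{proof}

For a line bundle, the same computation gives the usual Gysin sequence for the complement of the zero section.

\subsection{Recollection on $G$-bundles}
\label{sec:bundles}

Let $X_S=X_{S,E}$ be the relative Fargues--Fontaine curve. For $E'\supset E$, the map $X_{S,E'}\to X_{S,E}$ is finite \'etale of degree $[E':E]$. For a coherent sheaf $\mathcal{E}$ on $X_C$, let $\BC(\mathcal{E})$ be the v-sheaf $S\mapsto\HH^0(X_S,\mathcal{E})$. Let $G$ be a split reductive group over $E$.

\begin{enumerate}[(B1)]
\item \cite[II.2, II.3]{FS} We have $\BC(\Oo)=E$, and $\HH^1(X_S,\mathcal{E})$ vanishes v-locally for bundles of slopes $\geq0$. For torsion $\mathcal{E}$, the sheaf $\BC(\mathcal{E})$ is an iterated extension of $\deg\mathcal{E}$ affine lines. The stack of line bundles is $\Z\times BE^\times$. Effective divisors of degree $r$ form the v-sheaf $(\BC(\Oo(r))\setminus0)/E^\times=(\Div^1_E)^r/\Sigma_r$.
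\item \cite[III.2, III.4, III.5]{FS} The stack $\Bun_G$ has countably many Harder--Narasimhan strata $B\widetilde{G}_b$, and every stratum lies in an open finite union of strata. The group $\widetilde{G}_b$ is an extension of $G_b(E)$ by an iterated extension of spaces $\BC(\mathcal{E})$ with positive slopes. Their ranks add up to $n_b=(\dim G-\dim G_b)/2$ and their degrees to $d_b=\langle2\rho,\nu_b\rangle$. The trivial bundles form an open stratum $BG(E)$. If $G$ is simply connected, all other strata have $n_b,d_b\geq1$.
\item \cite[III.3, IV.1]{FS} For $x\in\Div^1_E(C)$, every $G$-bundle is v-locally a modification at $x$ of the trivial bundle. The Schubert cell $\Gr_\mu$ of modifications of type $\mu$ is an iterated affine line bundle over a flag variety \cite[VI.2]{FS}.
\item \cite[Lectures 19, 20]{SW20}, \cite[VI.2, VI.5]{FS} The Grassmannian of modifications of the trivial bundle at finitely many moving points is an increasing union of proper Schubert spaces. Over distinct points it is the product of the one-point Grassmannians. The one-point Grassmannian over $\Div^1_E$ is a union of Iwahori orbits, which are iterated affine line bundles. Their closures have Demazure resolutions by iterated $\mathbb{P}^1$-bundles.
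\end{enumerate}

The inclusion $E\subset\mathbb{C}_p$ defines a point $y\in\Div^1_E(C)$, compatibly with extension of $E$. Put $U_E=\Div^1_E\setminus\{y\}$, and fix a point $x\in U_E(C)$.

\begin{definition}
We denote by $\mathcal{B}_E$ the stack of $G$-bundles on $X_{S,E}$ with a trivialization of the fibre at $y$. It is a $G^{\an}$-torsor over $\Bun_G$.
\end{definition}

The trivial bundles form the open substack $\mathcal{Q}_E(G)\subset\mathcal{B}_E$. Pullback of bundles makes both into direct systems.

\section{Acyclic Banach--Colmez spaces}
\label{sec:bc}

We need a way to connect the functions $0$ and $1$ on the curve, although the regular functions form the totally disconnected set $E$. Allowing poles of high order is enough. The proof adapts Tate's decompletion argument \cite{Tat67}.

\begin{proposition}
\label{prop:bc}
The Banach--Colmez space of $\Oo(2)$ on $X_{C,\Q_p}$ is acyclic.
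\end{proposition}

\begin{proof}
Recall that $\mathbb{D}=\BC(\Oo(1))$ is the perfectoid open disc $|q-1|<1$ under multiplication \cite[II.2]{FS}. Fix a pseudo-uniformizer $\varpi\in C$ and $\alpha\in\overline{\F}_p\setminus\F_p$, and put $\varepsilon_1=1+\varpi^3$, $\varepsilon_2=1+\alpha\varpi^3$. For $a\in\Q_p^2$ write $\varepsilon^a=\varepsilon_1^{a_1}\varepsilon_2^{a_2}$. Then
\begin{equation}
\label{eq:eps}
|\varepsilon^a-1|=|\varpi|^3\qquad\text{for }a\in\Z_p^2\setminus p\Z_p^2.
\end{equation}
In particular $\varepsilon_1,\varepsilon_2$ are linearly independent sections of $\Oo(1)$, so they have different zeros. The sequence $0\to\Oo\to\Oo(1)^2\to\Oo(2)\to0$ gives $\BC(\Oo(2))=\mathbb{D}^2/\Q_p\gamma$, where $\gamma=(\varepsilon_1,\varepsilon_2)$.

(1) Let $S=\op{Spa}(R,R^+)$ be affinoid perfectoid, let $Y=S\times\BC(\Oo(2))$, and let $K$ be the cone of $\RG(S,\Oo^+)\to\RG(Y,\Oo^+)$. Let $\mathbb{B}\subset\mathbb{D}^2$ be the subgroup $|q_i-1|\leq|\varpi|$. The subgroups $p^{-j}\mathbb{B}$ exhaust $\mathbb{D}^2$. Hence $Y$ is the colimit of copies of $S\times\mathbb{B}/\Z_p\gamma$ along multiplication by $p$. The integral functions on $S\times\mathbb{B}$ are, up to almost isomorphism,
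$$
A=R^+\langle z_1^{1/p^\infty},z_2^{1/p^\infty}\rangle,\qquad z_i=(q_i-1)/\varpi.
$$
The transition maps $[p]^\ast$ kill $\HH^1(\Z_p,R^+/\varpi^N)$. So, with $\bar A=A/R^+$, the complex $K$ is almost isomorphic to
$$
\op{Rlim}_{j,N}\RG(\Z_p,\bar A/\varpi^N),
$$
where the transition maps in $j$ are $[p]^\ast$.

(2) Put $A_0=R^+\langle z_1,z_2\rangle$, and let $a$ run through $(\Z[1/p]\cap[0,1))^2$. The monomials $z^a$ form a topological basis of $A$ over $A_0$. The elements $(q-1)^a=\varpi^{a_1+a_2}z^a$ and the elements $q^a$ are two bases of the same $\F_p$-vector space. Therefore the completed direct sum $M=\widehat\bigoplus_aA_0q^a$ satisfies $\varpi^2A\subset M\subset A$.

The generator $\gamma$ acts by $q_i\mapsto\varepsilon_iq_i$. It preserves every summand of $M$, and is congruent to the identity modulo $\varpi^2$ on $A_0$. For $a\neq0$, equation~\eqref{eq:eps} gives $|\varepsilon^a-1|\geq|\varpi|^{3/p}>|\varpi|^2$. On $A_0q^a$, the operator $\gamma-1$ is thus $\varepsilon^a-1$ times an automorphism. So $\varpi^2$ kills the cohomology modulo $\varpi^N$ of the sum of these summands.

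On the remaining summand we have $[p^j]^\ast z_i=\varpi^{p^j-1}z_i^{p^j}$. Hence $[p^j]^\ast$ kills $A_0/R^+$ modulo $\varpi^N$ once $p^j>N$. Altogether, $\varpi^4[p^j]^\ast$ vanishes on $\HH^\bullet(\Z_p,\bar A/\varpi^N)$ for $p^j>N$. It follows that $K[1/\varpi]=0$.

(3) On the v-site, $\F_p$ is the fibre of $\varphi-1$ both on $\Oo^+$ and on $\Oo$. The map from $K$ to the corresponding cone for $\Oo$ factors $\varphi$-equivariantly through $K[1/\varpi]=0$. Taking fibres of $\varphi-1$, the identity of the cone of $\RG(S)\to\RG(Y)$ factors through zero.
\end{proof}

\begin{corollary}
\label{cor:module}
The sheaf of rings $\mathcal{R}=\colim_N\BC(\Oo(Nx))$ on the v-site is acyclic, and so is every sheaf of $\mathcal{R}$-modules.
\end{corollary}

\begin{proof}
The bundle $\Oo(2m)$ on $X_{C,E}$ is the pullback of $\Oo(2)$ from $X_{C,\Q_p}$. Its Banach--Colmez space is therefore the $m$-th power of the one in Proposition~\ref{prop:bc}. For $N\geq2m$, the space $\BC(\Oo(Nx))$ is an extension of an iterated extension of affine lines by $\BC(\Oo(2mx))$. By Lemma~\ref{lem:line} it is acyclic, hence so is $\mathcal{R}$.

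Let $\mathcal{M}$ be an $\mathcal{R}$-module and $B$ a test space. The sections $0$ and $1$ of $\mathcal{R}\times B\times\mathcal{M}\to B\times\mathcal{M}$ induce the same map on cohomology. Composing with scalar multiplication, the identity and the zero map of $\mathcal{M}$ induce the same map on $\HH^\bullet(B\times\mathcal{M})$.
\end{proof}

\section{Trivial bundles and unstable strata}
\label{sec:strata}

In this section we show that the non-trivial bundles do not affect cohomology in low degrees. The point is that, by (D5), the automorphism groups contribute their dimension over $\Q_p$ to the dimension of a stratum.

\begin{lemma}
\label{lem:dim}
Let $G$ be a split reductive group over $E$. Then $\Bun_G$ is smooth of dimension $m\dim G$, and the stratum $B\widetilde{G}_b$ is smooth of dimension $m\dim G_b+mn_b-2d_b$.
\end{lemma}

\begin{proof}
(1) Consider the stack of modifications of type $\mu$ at $x$ between two $G$-bundles. By (B3), its two projections to $\Bun_G$ are smooth of the same dimension $\delta_\mu$. Let $W_\mu$ be the open substack on which the first bundle is trivial. It is smooth over $BG(E)$, so it is smooth of dimension $\delta_\mu+m\dim G$. The second projections $W_\mu\to\Bun_G$ are jointly surjective by (B3). Now apply (D3).

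(2) Let $\mathcal{E}$ be a bundle on $X_C$ of rank $r$ and degree $d$ with positive slopes. It is generically generated by global sections, so there is an inclusion $\Oo^r\subset\mathcal{E}$ with torsion quotient. By (B1), the surjection $B(E^r)\to B(\BC(\mathcal{E}))$ has as fibre an iterated extension of $d$ affine lines. It is therefore smooth of dimension $2d$. By (D3) and (D5), $B(\BC(\mathcal{E}))$ is smooth of dimension $mr-2d$.

By (B2), the map $B\widetilde{G}_b\to BG_b(E)$ is a composite of maps whose fibres are such stacks. Adding up the dimensions gives the claim.
\end{proof}

\begin{proposition}
\label{prop:strata}
Let $G$ be split, semisimple and simply connected over $E$, and let $B$ be a test space. Then restriction
$$
\HH^i(B\times\mathcal{B}_E)\to\HH^i(B\times\mathcal{Q}_E(G))
$$
is an isomorphism for $i\leq m$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dim}, a non-trivial stratum of $\Bun_G$ has codimension
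$$
m(\dim G-\dim G_b)-mn_b+2d_b=mn_b+2d_b\geq m+2.
$$
The same holds for its preimage in $B\times\mathcal{B}_E$, relative to $B$, because $\mathcal{B}_E\to\Bun_G$ is smooth.

Exhaust $B\times\mathcal{B}_E$ by open substacks, starting with the trivial locus and adding one closed stratum at a time. By Lemma~\ref{lem:purity}, the fibre of each restriction map on $\RG$ lies in degrees $\geq m+2$. This property is preserved by extensions and by derived inverse limits.
\end{proof}

\section{Meromorphic trivializations}
\label{sec:mero}

We next replace $\mathcal{B}_E$ by a space built from affine Grassmannians. For $G=\mathbb{G}_m$ this already determines the cohomology of $U_E$.

\begin{definition}
Let $S$ be a test space. A \emph{support} over $S$ is a finite union $Z\subset S\times U_E$ of graphs of maps $S\to U_E$. We denote by $\Gr_Z\to S$ the sheaf of $G$-bundles on the curve with a trivialization outside the divisors making up $Z$, meromorphic along them. Let $\mathcal{G}_E$ be the sheafification of $S\mapsto\colim_Z\Gr_Z(S)$.
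\end{definition}

The supports over $S$ form a filtered poset. Since they avoid $y$, restricting the trivialization to $y$ defines a map $\mathcal{G}_E\to\mathcal{B}_E$. Pullback of bundles and of supports makes this a map of direct systems.

\subsection{Acyclicity of the space of trivializations}

\begin{proposition}
\label{prop:mero}
Let $G$ be a split reductive group over $E$. Then $\mathcal{G}_E\to\mathcal{B}_E$ is a torsor under an acyclic sheaf of groups.
\end{proposition}

\begin{proof}
(1) Let $\mathcal{K}\supset\mathcal{R}$ be the sheaf of meromorphic functions on the curve with poles in some support. Evaluation at $y$ maps $\mathcal{R}$, hence $\mathcal{K}$, onto the affine line. Let $\mathfrak{m}\subset\mathcal{K}$ be the kernel.

A section $f$ of $\mathcal{K}$ with $f(y)$ invertible is itself invertible. Indeed, locally $f$ is a section of $\Oo(D)$ for an effective divisor $D$ avoiding $y$, and this section is non-zero on every fibre. By (B1) its divisor of zeros is v-locally a sum of divisors of degree one, and these avoid $y$.

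(2) The big cell of $G$ is a product of copies of $\mathbb{G}_a$ and $\mathbb{G}_m$, and is the non-vanishing locus of a function on $G$. Its translates by representatives of the Weyl group cover $G$. By (1), the evaluation $G(\mathcal{K})\to G^{\an}$ is therefore surjective, and its kernel lies in the $\mathcal{K}$-points of the big cell. As a sheaf of sets, the kernel is thus isomorphic to $\mathfrak{m}^{\dim G}$. This is an $\mathcal{R}$-module, so it is acyclic by Corollary~\ref{cor:module}.

(3) By (B3), a framed bundle has v-locally a meromorphic trivialization outside $x$. By (2) we can adjust it to agree with the framing at $y$. Two such trivializations differ by a unique element of the kernel in (2).
\end{proof}

\subsection{The rank one case}

For $E'\supset E$, the preimage of $U_E$ in $\Div^1_{E'}$ is finite \'etale over $U_E$ and is contained in $U_{E'}$. Restriction followed by the trace gives maps
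$$
\HH^i(B\times U_{E'}^j)\to\HH^i(B\times U_E^j).
$$
We call them the \emph{trace maps}.

\begin{proposition}
\label{prop:trace}
Let $i\geq0$ and $j\geq1$. For every $E$ there is $E'$ such that the trace map above is zero for all test spaces $B$.
\end{proposition}

\begin{proof}
(1) Take $G=\mathbb{G}_m$. By (B1), $\mathcal{G}_E$ is the free abelian sheaf $\Z[U_E]$, and $\mathcal{B}_E$ is an abelian sheaf $\mathcal{P}_E$ in an extension
$$
0\to\mathbb{G}_m^{\an}/E^\times\to\mathcal{P}_E\to\Z\to0.
$$
By Proposition~\ref{prop:mero}, the homomorphism $\Z[U_E]\to\mathcal{P}_E$ is surjective and its kernel $\mathcal{N}$ is acyclic.

Every abelian sheaf $\mathcal{N}$ has a functorial resolution by finite sums of sheaves $\Z[\mathcal{N}^n]$, the Breen--Deligne resolution \cite[Lecture IV]{Sch19}. Comparing with the resolution of the zero sheaf shows that $\op{R}\underline{\op{Hom}}(\mathcal{N},\F_p)=0$. Hence, with derived tensor powers,
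$$
\RG(B\times U_E^j)=\op{RHom}_B(\Z[U_E]^{\otimes j},\F_p)=\op{RHom}_B(\mathcal{P}_E^{\otimes j},\F_p).
$$
The trace maps are induced by pullback of divisors, and so by the transition maps of $\mathcal{P}_E$.

(2) Multiplication by $p$ on $\mathbb{G}_m^{\an}/E^\times$ is surjective. As $\zeta\in E$, its kernel is $E^\times/p$. So $\mathcal{P}_E\otimes^{\mathbb{L}}\F_p$ has homology sheaves $\F_p$ in degree zero and $E^\times/p$ in degree one. The transition maps act on them by $[E':E]$ and by the natural map $E^\times/p\to E'^\times/p$. Both vanish as soon as $E'$ contains the $p$-th roots of all elements of $E$.

The transition map then vanishes on the finitely many homology sheaves of the $j$-th tensor power over $\F_p$. A composite of $j+1$ such maps vanishes on the groups in (1).
\end{proof}

\section{Cohomology of the Grassmannian}
\label{sec:gr}

In this section $G$ is split, semisimple and simply connected. We show that the cohomology of $\Gr_Z$ is built from functions on the support $Z$ by polynomial functors. This reduces the pro-acyclicity of $\mathcal{G}_E$ to Proposition~\ref{prop:trace}.

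\subsection{Local structure}

\begin{lemma}
\label{lem:cells}
Let $\pi:\Gr\to\Div^1_E$ be the one-point Grassmannian. Then $\op{R}^\bullet\pi_\ast\F_p$ is the constant sheaf attached to a connected graded algebra $H$, of finite type and concentrated in even degrees. This identification is compatible with extension of $E$. In a given degree, it holds already for all sufficiently large Schubert subspaces.
\end{lemma}

\begin{proof}
Let $\Omega$ be an Iwahori orbit of rank $d$ as an iterated affine line bundle. Its Demazure resolution is proper and an isomorphism over $\Omega$. By v-descent, the cohomology of the closure of $\Omega$ relative to its boundary can be computed on the resolution. By (D1) and Lemma~\ref{lem:line}, the relative direct image is therefore canonically $\F_p[-2d]$.

There are finitely many orbits for each $d$, and one for $d=0$. Filtering by $d$, the spectral sequence degenerates for reasons of parity. So $\op{R}^{2d}\pi_\ast\F_p$ is constant, with a basis indexed by the orbits of rank $d$, and the odd direct images vanish. The product is constant because $\Div^1_E$ is connected.

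Finally, $X_{S,E'}\to X_{S,E}$ is \'etale. Hence the Grassmannian for $E'$, with its orbits, is the pullback of the one for $E$.
\end{proof}

Let $Z$ be a support over a test space $S$. Over a component $s\in\pi_0S$, any two of the graphs in $Z$ coincide or are disjoint. So $Z$ defines a finite set $Z_s$. Let $\mathcal{F}_Z$ be the sheaf on $\pi_0S$ of locally constant $\F_p$-valued functions on $Z$. Its stalks are $\F_p^{Z_s}$.

Apply the description at the start of Section~\ref{sec:prelims} to the Schubert subspaces of $\Gr_Z$. By (B4) and Lemma~\ref{lem:cells}, their cohomology stabilizes in each degree, uniformly in $s$. Thus $\HH^\bullet(\Gr_Z)$ is the algebra of sections of a sheaf of graded algebras $\mathcal{H}_Z$ on $\pi_0S$, with stalks $H^{\otimes Z_s}$. Restriction to the Grassmannian of a single graph in $Z$ gives a map from $\mathcal{H}_Z$ to the constant sheaf $H$. These maps agree where the graphs meet, and so combine to a map
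\begin{equation}
\label{eq:res}
\mathcal{H}_Z\to H\otimes\mathcal{F}_Z.
\end{equation}

\begin{lemma}
\label{lem:borel}
As an algebra, $H\cong\bigotimes_i\F_p[a_i]/(a_i^{n_i})$, where each $n_i$ is a power of $p$ or is infinite.
\end{lemma}

\begin{proof}
By Borel's theorem \cite[Theorem 3C.4]{Hat02}, it suffices to find a map of graded algebras $H\to H\otimes H$ whose composites with both projections to $H$ are the identity.

Choose points $x_n\neq x$ of $U_E(C)$ converging to $x$. They exist because the sections of $\Oo(1)$ form a Banach space of infinite dimension over $E$. Let $S$ be the test space $(\mathbb{N}\cup\{\infty\})\times\op{Spa}C$. Let $Z$ be the union of the constant section $x$ and the section given by the sequence. The stalks of $\mathcal{H}_Z$ are $H\otimes H$ at $n$ and $H$ at $\infty$. Both maps $\mathcal{H}_Z\to H$ are the identity at $\infty$.

Fix a degree $b$. The truncation of $H$ in degrees $\leq b$ is a finite algebra. Its identification with the truncated stalk at $\infty$ therefore extends to an algebra map over a neighbourhood of $\infty$, compatible with the two maps to $H$. Evaluating at a large $n$ gives the required map in degrees $\leq b$. For each $b$ there are only finitely many such maps, so K\"onig's lemma yields one in all degrees.
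\end{proof}

For a finite-dimensional $\F_p$-vector space $V$, define the graded algebra
$$
\Phi(V)=\bigotimes_i\op{Sym}(V)/(v^{n_i}:v\in V),
$$
where the $i$-th copy of $V$ has the degree of $a_i$. For $b>0$, its part $\Phi^b$ of degree $b$ is a polynomial functor with $\Phi^b(0)=0$, cf. Appendix~\ref{sec:poly}. We apply functors to the sheaves $\mathcal{F}_Z$ stalk by stalk.

\begin{proposition}
\label{prop:local}
Filter $\mathcal{H}_Z$ by the powers of its augmentation ideal. The filtration is finite in each degree, and there is an isomorphism $\op{gr}\mathcal{H}_Z\cong\Phi(\mathcal{F}_Z)$, natural in $(S,Z)$.

Let $Z'$ be the preimage of $Z$ at level $E'$. Then the map on $\op{gr}$ induced by $\Gr_Z\to\Gr_{Z'}$ is $\Phi$ applied to the trace $\mathcal{F}_{Z'}\to\mathcal{F}_Z$.
\end{proposition}

\begin{proof}
Let $Q$ be the space of indecomposables of $H$, with basis $(a_i)$. The map \eqref{eq:res} identifies the indecomposables of $\mathcal{H}_Z$ with $Q\otimes\mathcal{F}_Z$, as one sees on stalks. This gives a natural surjection $\op{Sym}(Q\otimes\mathcal{F}_Z)\to\op{gr}\mathcal{H}_Z$.

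On the stalk at $s$, the kernel is generated by the elements $(a_i\otimes\delta_z)^{n_i}$, where $\delta_z$ is the characteristic function of $z\in Z_s$. The $n_i$ are powers of $p$, so these generate the same ideal as all $(a_i\otimes v)^{n_i}$ with $v\in\F_p^{Z_s}$. This proves the first claim.

Over $s$, the map $\Gr_Z\to\Gr_{Z'}$ sends the factor of $z\in Z_s$ diagonally to the factors of the points above $z$. On cohomology it multiplies these tensor factors, and on indecomposables it adds them. The map on indecomposables determines the map on $\op{gr}$.
\end{proof}

\subsection{Global structure}

\begin{proposition}
\label{prop:global}
Let $G$ be split, semisimple and simply connected. Then the system $(\mathcal{G}_E)$ is pro-acyclic.
\end{proposition}

\begin{proof}
(1) Fix a test space $B$. Let $\mathcal{C}_E$ be the category of pairs $(S,Z)$, where $S$ is a test space over $B$ and $Z$ is a support over $S$. A morphism $(S_1,Z_1)\to(S_2,Z_2)$ is a map $f:S_1\to S_2$ over $B$ with $Z_1\subset f^{-1}Z_2$. Write $Z^j$ for the $j$-th power of $Z$ over $S$. We claim that
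$$
B\times\mathcal{G}_E=\op{hocolim}_{\mathcal{C}_E}\Gr_Z\qquad\text{and}\qquad B\times U_E^j=\op{hocolim}_{\mathcal{C}_E}Z^j\quad(j\geq0).
$$
Indeed, evaluate the first homotopy colimit, formed in presheaves, on a test space $S_0$. The result is the nerve of the category of triples $(S,Z,S_0\to\Gr_Z)$. Pulling back $Z$ retracts this nerve onto the part where $S=S_0$. The supports over $S_0$ form a filtered poset, so that part is equivalent to the set $\colim_Z\Gr_Z(S_0)$. The second formula is proved in the same way.

(2) For a polynomial functor $\Psi$, put
$$
\Lambda^a_E(\Psi)=\op{R}^a\lim_{\mathcal{C}_E^{\mathrm{op}}}\Gamma(\pi_0S,\Psi(\mathcal{F}_Z)).
$$
Taking preimages of supports, together with the trace on $\mathcal{F}$, defines maps $\Lambda^a_{E'}(\Psi)\to\Lambda^a_E(\Psi)$. Sections over a profinite set are exact. So $\Psi\mapsto(\Lambda_E^\bullet(\Psi))_E$ is a cohomological functor with values in pro-groups. To get statements uniform in $B$, we take the product of these groups over all $B$.

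For the $j$-th tensor power $T^j$ we have $\Gamma(\pi_0S,T^j\mathcal{F}_Z)=\RG(Z^j)$. By (1), $\Lambda^a_E(T^j)=\HH^a(B\times U_E^j)$, and the transition maps are the trace maps. Proposition~\ref{prop:trace} says that this pro-group is zero for $j\geq1$. By Lemma~\ref{lem:poly}, the same holds for every polynomial functor $\Psi$ with $\Psi(0)=0$.

(3) By (1) there is a first quadrant spectral sequence, compatible with extension of $E$,
$$
\op{R}^a\lim_{\mathcal{C}_E^{\mathrm{op}}}\HH^b(\Gr_Z)\Rightarrow\HH^{a+b}(B\times\mathcal{G}_E).
$$
The row $b=0$ is $\HH^\bullet(B)$, by the case $j=0$ of (1). For $b>0$, Proposition~\ref{prop:local} gives a finite filtration of $\HH^b(\Gr_Z)$ whose graded quotient is $\Gamma(\pi_0S,\Phi^b(\mathcal{F}_Z))$. By (2), all terms with $b>0$ are zero as pro-groups.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

It remains to combine the three comparisons for simply connected groups, and to pass to general groups.

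\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
We may discard small fields $E$, and so assume that all groups which occur are defined and split over $E$.

(1) Let $G$ be semisimple and simply connected. By Propositions~\ref{prop:global} and~\ref{prop:mero}, the system $(\mathcal{B}_E)$ is pro-acyclic. Since $m=[E:\Q_p]$ tends to infinity, Proposition~\ref{prop:strata} shows that $(\mathcal{Q}_E(G))$ is pro-acyclic.

(2) For $G$ finite, $\mathcal{Q}_E(G)$ is a point. For $G=\mathbb{G}_a$, it is an affine line bundle over the acyclic stack $BE$.

For $G=\mathbb{G}_m$, it is the complement of the zero section in a line bundle over $BE^\times$. The first Chern class $u$ of this bundle restricts to a generator of $\HH^2(\mu(E),\F_p)$. We have $E^\times\cong\mu(E)\times\Z\times\Z_p^m$. Hence $\HH^\bullet(BE^\times)$ is free over $\F_p[u]$, and its quotient by $u$ is generated by classes of degree one. By the Gysin sequence, $\HH^\bullet(B\times\mathcal{Q}_E(\mathbb{G}_m))$ is the tensor product of $\HH^\bullet(B)$ with this quotient. Classes of degree one at level $E'$ vanish at level $E$ once $E^\times\subset(E'^\times)^p$.

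(3) Let $1\to N\to G\to G'\to1$ be exact, and let $\Gamma_E$ be the image of $G(E)$ in $G'(E)$. It is open and of finite index, since $\HH^1(E,N)$ is finite. Thus $G'(E)\subset\Gamma_{E'}$ for large $E'$, and the systems $(G'^{\an}/\Gamma_E)$ and $(\mathcal{Q}_E(G'))$ are ind-isomorphic.

The map $\mathcal{Q}_E(G)\to G'^{\an}/\Gamma_E$ has fibre $\mathcal{Q}_E(N)$, and local sections of $G^{\an}\to G'^{\an}/\Gamma_E$ trivialize it at all higher levels at once. By Lemma~\ref{lem:leray}, if the theorem holds for $N$, then it holds for $G$ if and only if it holds for $G'$.

Taking $N$ finite extends (1) to all semisimple groups. Every linear algebraic group is an iterated extension of semisimple groups and of the groups in (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $BG(E)\to BG^{\an}$ has fibre $\mathcal{Q}_E(G)$. By Theorem~\ref{thm:fibre} and Lemma~\ref{lem:leray}, the maps
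$$
\HH^i(BG^{\an})\to\HH^i_{\cts}(G(E),\F_p)
$$
form an isomorphism from a constant pro-group. This is the precise statement in the theorem, and it implies the statement about the limit.

It remains to identify the source. In characteristic zero, analytification preserves \'etale cohomology with finite coefficients \cite[Theorem 3.8.1]{Hub96}, and this agrees with v-cohomology \cite[\S\S14, 15]{Sch17}. Applying this to the powers of $G$ gives $\HH^\bullet(BG^{\an})=\HH^\bullet_{\et}(BG,\F_p)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, $\HH^{\cts}_\bullet(G(k),\F_p)$ is the dual of $\HH^\bullet_{\et}(BG,\F_p)$. Under this identification, $\kappa$ is the comparison map of the isomorphism conjecture.

(1) There is a map of simplicial schemes $B(G(k[V]))\times V\to BG$. Pull back a class in $\HH^i_{\et}(BG,\F_p)$ and pair it with a class in $\HH_i(G(k[V]),\F_p)$. The result lies in $\HH^0(V,\F_p)$, so it has the same value at all points.

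(2) The comparison map is surjective on homology \cite{FM84,Mil83}, and $k\cong\mathbb{C}$.

(3) The conjecture holds for the virtually abelian group $N$. For odd $p$, the map $BN\to B\op{SL}_2$ is an isomorphism on mod $p$ cohomology.
\end{proof}

\begin{remark}
The topology of $G(E)$ enters through Proposition~\ref{prop:strata}. A continuous class of low degree extends from the trivial bundles to all bundles. We know of no way to extend a class which is defined only on the discrete group.
\end{remark}

\appendix
\section{Polynomial functors}
\label{sec:poly}

We record the d\'evissage used in Section~\ref{sec:gr}. It is a standard argument in functor homology, in the style of Pirashvili, cf. \cite{FFPS03}.

Let $\Psi$ be a functor from finite-dimensional $\F_p$-vector spaces to the same category. Its $j$-th cross effect $\op{cr}_j\Psi(V_1,\dots,V_j)$ is the summand of $\Psi(V_1\oplus\dots\oplus V_j)$ killed by all the projections which omit one $V_i$. This construction is exact in $\Psi$. The functor is \emph{polynomial of degree at most $j$} if $\op{cr}_{j+1}\Psi=0$. Polynomial functors are closed under subquotients, and include the tensor powers $T^j$ and the symmetric powers.

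\begin{lemma}
\label{lem:poly}
Let $(\Lambda^a)_{a\geq0}$ be a cohomological functor from polynomial functors to an abelian category. Assume that $\Lambda^a(T^j)=0$ for all $a\geq0$ and $j\geq1$. Then $\Lambda^a(\Psi)=0$ for all $a$ and all polynomial $\Psi$ with $\Psi(0)=0$.
\end{lemma}

\begin{proof}
We use induction on $a$, with $\Lambda^{-1}=0$, and for fixed $a$ induction on the degree $j$ of $\Psi$. If $j=0$, then $\Psi=0$.

For $j\geq1$, the functor $\op{cr}_j\Psi$ is additive in each variable. Hence it equals $M\otimes V_1\otimes\dots\otimes V_j$ for a finite-dimensional space $M$. The diagonal $V\to V^j$, followed by projection to the cross effect, defines $\theta:\Psi\to M\otimes T^j$. On $j$-th cross effects, $\theta$ is the map $M\to M\otimes\F_p[\Sigma_j]$ whose component at the neutral element is the identity. So it is injective there, and $\ker\theta$ has degree less than $j$.

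Now $\Lambda^a(\ker\theta)=0$ by induction on $j$. The object $\Lambda^a(\op{im}\theta)$ lies between $\Lambda^{a-1}(\op{coker}\theta)=0$ and $\Lambda^a(M\otimes T^j)=0$ in an exact sequence, so it vanishes. Therefore $\Lambda^a(\Psi)=0$.
\end{proof}

\begin{thebibliography}{GKRW20}

\bibitem[ALM24]{ALM24}
J. Ansch\"utz, A.-C. Le Bras and L. Mann. A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve. arXiv:2412.20968.

\bibitem[BMR+26]{BMR26}
T. Barthel, L. Mann, R. Ray, T.M. Schlank, A. Senger, J. Weinstein and X. Zhou. On the chromatic splitting conjecture in coheight 1. arXiv:2611.27879.

\bibitem[DLH25]{DLH25}
A. Dotto and B.V. Le Hung. Cohomology of $p$-adic Chevalley groups. arXiv:2507.13500.

\bibitem[Far20]{Far20}
L. Fargues. Simple connexit\'e des fibres d'une application d'Abel--Jacobi et corps de classes local. Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 89--124.

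\bibitem[FS21]{FS}
L. Fargues and P. Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem[FFPS03]{FFPS03}
V. Franjou, E.M. Friedlander, T. Pirashvili and L. Schwartz. Rational representations, the Steenrod algebra and functor homology. Panoramas et Synth\`eses 16. Soc. Math. France, 2003.

\bibitem[FM84]{FM84}
E.M. Friedlander and G. Mislin. Cohomology of classifying spaces of complex Lie groups and related discrete groups. Comment. Math. Helv. 59 (1984), 347--361.

\bibitem[Gai13]{Gai13}
D. Gaitsgory. Contractibility of the space of rational maps. Invent. Math. 191 (2013), 91--196.

\bibitem[GL19]{GL19}
D. Gaitsgory and J. Lurie. Weil's conjecture for function fields, Volume I. Annals of Mathematics Studies 199. Princeton University Press, 2019.

\bibitem[GKRW20]{GKRW}
S. Galatius, A. Kupers and O. Randal-Williams. $E_\infty$-cells and general linear groups of infinite fields. arXiv:2005.05620.

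\bibitem[HaM22]{HM22}
D. Hansen and L. Mann. $p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence. arXiv:2207.04073.

\bibitem[Hat02]{Hat02}
A. Hatcher. Algebraic topology. Cambridge University Press, 2002.

\bibitem[HeM24]{HeM24}
C. Heyer and L. Mann. 6-functor formalisms and smooth representations. arXiv:2410.13038.

\bibitem[Hub96]{Hub96}
R. Huber. \'Etale cohomology of rigid analytic varieties and adic spaces. Vieweg, 1996.

\bibitem[KS24]{KS24}
M.B. Kang and A. Salch. The mod $p$ cohomology of the Morava stabilizer group at large primes. arXiv:2410.24171.

\bibitem[Man22]{Man22}
L. Mann. A $p$-adic 6-functor formalism in rigid-analytic geometry. arXiv:2206.02022.

\bibitem[Mil83]{Mil83}
J. Milnor. On the homology of Lie groups made discrete. Comment. Math. Helv. 58 (1983), 72--85.

\bibitem[Moo68]{Moo68}
C.C. Moore. Group extensions of $p$-adic and adelic linear groups. Publ. Math. IH\'ES 35 (1968).

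\bibitem[Pan86]{Pan86}
I.A. Panin. The Hurewicz theorem and $K$-theory of complete discrete valuation rings. Izv. Akad. Nauk SSSR Ser. Mat. 50 (1986), 763--775.

\bibitem[Sch17]{Sch17}
P. Scholze. \'Etale cohomology of diamonds. arXiv:1709.07343.

\bibitem[Sch19]{Sch19}
P. Scholze. Lectures on condensed mathematics. Lecture notes, Bonn, 2019.

\bibitem[SW20]{SW20}
P. Scholze and J. Weinstein. Berkeley lectures on $p$-adic geometry. Annals of Mathematics Studies 207. Princeton University Press, 2020.

\bibitem[Sus83]{Sus83}
A.A. Suslin. On the $K$-theory of algebraically closed fields. Invent. Math. 73 (1983), 241--245; and On the $K$-theory of local fields. J. Pure Appl. Algebra 34 (1984), 301--318.

\bibitem[Tat67]{Tat67}
J. Tate. $p$-divisible groups. In: Proceedings of a conference on local fields (Driebergen, 1966), 158--183. Springer, 1967.

\bibitem[Wen14]{Wen14}
M. Wendt. Homology of $\op{SL}_2$ over function fields I: parabolic subcomplexes. Preprint, arXiv, April 2014.

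\bibitem[Wig73]{Wig73}
D. Wigner. Algebraic cohomology of topological groups. Trans. Amer. Math. Soc. 178 (1973), 83--93.

\end{thebibliography}
\end{document}
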